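\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\O{\mathcal{O}}
\def\CH{\mathrm{CH}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dlog}{dlog}

\title{Stably non-rational Fermat hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the complex Fermat quartics of dimensions $3$, $4$ and $5$ are not stably rational, although the Fermat quartic threefold is unirational. More generally, the hypersurface
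$$
x_1^d+\ldots+x_N^d=0
$$
of degree $d\ge 4$ is not stably rational if $N\le d+\frac{d}{p}+\ldots+\frac{d}{p^k}$ for a prime power $p^k$ dividing~$d$, with three possible exceptions of degree~$8$.
\end{abstract}

\sloppy
\maketitle

\section{Introduction}
\label{section:intro}

Fix positive integers $d$ and $n$, and put $N=n+2$. Let $X_d^n$ be the Fermat hypersurface of degree $d$ and dimension $n$ over $\mathbb{C}$, that is, the hypersurface in $\P^{N-1}$ with equation
\begin{equation}
\label{eq:Fermat}
x_1^d+x_2^d+\ldots+x_N^d=0.
\end{equation}
It is smooth, and it is a Fano variety exactly when $N>d$.

The quartic threefold $X_4^3$ is non-rational by the theorem of Iskovskikh and Manin~\cite{IM}. Rationality has also been decided for some highly symmetric singular quartic threefolds. For instance, Beauville \cite{Beauville} proved that all but four members of the pencil of $\mathfrak{S}_6$-invariant quartics are non-rational, and Cheltsov and Shramov \cite{CS} completed the proof that these four are rational. However, the methods of \cite{IM} and \cite{Beauville} do not tell whether a given quartic is \emph{stably rational}, that is, whether its product with some projective space is rational. The first case to consider is

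\begin{problem}
\label{problem:Fermat}
Is the Fermat quartic threefold stably rational? Which of the hypersurfaces $X_d^n$ are stably rational?
\end{problem}

A projective variety $X$ is called \emph{universally $\CH_0$-trivial} if the degree map $\CH_0(X_F)\to\Z$ is an isomorphism for every extension $F$ of the ground field. For smooth $X$, this is equivalent to the existence of an integral decomposition of the diagonal. Smooth projective varieties that are stably rational, or only retract rational, have this property, see \cite[\S1]{CTP}. Developing the specialization method of Voisin \cite{Voisin}, Colliot-Th\'el\`ene and Pirutka \cite{CTP} showed that a very general quartic threefold does not have it. Using Koll\'ar's differential forms in positive characteristic \cite{Kollar}, Totaro obtained

\begin{theorem}[{\cite{Totaro}}]
\label{theorem:Totaro}
A very general hypersurface of dimension $n\ge 3$ and degree $d\ge 2\lceil\frac{n+2}{3}\rceil$ is not universally $\CH_0$-trivial.
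\end{theorem}

Schreieder \cite{Schreieder} replaced this bound by a logarithmic one, and Hotchkiss \cite{Hotchkiss} has recently treated all degrees $d\ge 5$. Very general quartic fivefolds were handled in \cite{NO} and \cite{PS}; for quartics of higher dimension, see \cite{Ottem} and \cite{BBPZ}.

The specialization method starts with a carefully chosen degenerate variety and draws conclusions about its smoothings. This can give examples over $\Q$, as in \cite{Totaro}, but it need not apply to a hypersurface given in advance. The difference matters. A very general cubic threefold is not universally $\CH_0$-trivial \cite{EGS}, whereas Fermat cubics of dimension at least two are universally $\CH_0$-trivial \cite{CT}, and some smooth cubic threefolds are even stably rational~\cite{TZ}. Our first result answers the first question of Problem~\ref{problem:Fermat}.

\begin{theorem}
\label{theorem:quartics}
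The Fermat quartics $X_4^3$, $X_4^4$ and $X_4^5$ are not universally $\CH_0$-trivial. In particular, they are neither stably rational nor retract rational. The threefold $X_4^3$ is unirational.
\end{theorem}

The first assertion is the case $d=4$ of

\begin{theorem}
\label{theorem:main}
Let $d\ge 4$. Write $d=p^kq$, where $p$ is a prime, $k\ge 1$, and $q$ is not divisible by~$p$. Suppose that
$$
n+2\le d+\frac{d}{p}+\ldots+\frac{d}{p^k},
$$
and that $(d,n)$ is none of the pairs $(8,7)$, $(8,8)$, $(8,9)$. Then $X_d^n$ is not universally $\CH_0$-trivial.
\end{theorem}

For $d=2^k$ the inequality reads $n\le 2d-3$, while Theorem~\ref{theorem:Totaro} requires $n\le\frac{3}{2}d-2$.

The reason behind Theorem~\ref{theorem:main} is that all $p$-adic points of $X_d^n$ lie close to a complete intersection of multidegree $(d,\frac{d}{p},\ldots,\frac{d}{p^k})$. The usual local formulas for a canonical form on this complete intersection define rational forms on $X_d^n$ that agree up to a $p$-adically small error. We prove in Theorem~\ref{theorem:criterion} that such an approximate form obstructs universal $\CH_0$-triviality. The hypotheses of this criterion are inequalities, so that we never have to resolve the singularities of a reduction modulo~$p$, which in general are not isolated.

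\begin{remark}
\label{remark:credit}
For $k=1$, the reductions of our forms are the forms on inseparable covers found by Koll\'ar \cite{Kollar}, and the idea to play them against zero-cycles is due to Totaro \cite{Totaro}. The principle that an obstruction only has to vanish over the singular locus comes from the work of Schreieder, see \cite{Schreieder}. The seminorm we use is a version of the K\"ahler seminorm of Temkin \cite{Temkin}. The unirationality construction is that of Segre \cite{Segre}; our only addition is the observation that for $X_4^3$ the conic bundle of asymptotic directions has a rational section.
\end{remark}

In Section~\ref{section:forms} we prove the criterion. In Section~\ref{section:Witt} we construct approximate forms on Fermat hypersurfaces, and in Section~\ref{section:five} we deduce Theorem~\ref{theorem:main} for $d\ge 5$. Quartics need finer estimates. These are made in Section~\ref{section:fivefold} for the fivefold, and in Section~\ref{section:threefold} for the threefold and the fourfold; the latter section relies only on Section~\ref{section:forms}. In Section~\ref{section:unirational} we prove that $X_4^3$ is unirational.

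The fields $\mathbb{C}$ and $\overline{\Q}_p$ are isomorphic. Thus, in Sections~\ref{section:forms}--\ref{section:threefold} we work over a finite extension $K$ of $\Q_p$, chosen so large that it contains the finitely many algebraic numbers that appear in the argument. We write $\O$ for its ring of integers and $\varpi$ for a uniformizer. The symbol $O(\delta)$ stands for an element of absolute value at most $\delta$, or a form of seminorm at most~$\delta$; there is no implied constant.

\section{Differential forms over valued fields}
\label{section:forms}

By a \emph{valued field} we mean a field $E\supset K$ with a discrete absolute value that extends the absolute value of $K$. For $r\ge 1$ and $w\in\Omega^r_{E/K}$, let $\|w\|$ be the infimum of $\max_s|c_s|$ over all expressions
$$
w=\sum_s c_s\dlog a_{s1}\wedge\ldots\wedge\dlog a_{sr},\qquad c_s\in E,\quad a_{sj}\in E^*.
$$
This is an ultrametric seminorm. It satisfies $\|w\wedge w'\|\le\|w\|\,\|w'\|$, and
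$$
\|dx\|\le|x-c|\quad\text{for all } x\in E,\ c\in K.
$$
A \emph{valued point} of a $K$-variety $X$ is a $K$-morphism $\mathrm{Spec}\,E\to X$, where $E$ is a valued field. Functions and forms on $X$ are measured at a valued point by pulling them back to~$E$.

\begin{definition}
\label{definition:dominant}
Let $X$ be a variety in a projective space over $K$, and let $\{D_\alpha\}$ be a finite set of homogeneous polynomials of the same degree without common zeros on~$X$. An index $\alpha$ is \emph{dominant} at a valued point if $|D_\alpha|\ge|D_\beta|$ there for all~$\beta$.
\end{definition}

\begin{theorem}
\label{theorem:criterion}
In this notation, assume that $X$ is projective. Let $r\ge 1$, and for each $\alpha$ let $\eta_\alpha$ be a regular $r$-form on $X\cap\{D_\alpha\ne 0\}$. Suppose that
\begin{itemize}
\item[(i)] there is a constant $c<1$ such that $\|\eta_\alpha-\eta_\beta\|\le c$ at every valued point where both $\alpha$ and $\beta$ are dominant;
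\item[(ii)] there are an index $\alpha_0$, a smooth affine $\O$-scheme $\mathcal{Y}$ and a morphism $\mathcal{Y}_K\to X\cap\{D_{\alpha_0}\ne 0\}$ such that all $D_\beta/D_{\alpha_0}$ extend to regular functions on $\mathcal{Y}$, and $\eta_{\alpha_0}$ extends to a section of $\Omega^r_{\mathcal{Y}/\O}$ whose restriction to the special fiber is not zero.
\end{itemize}
Then $X_{\overline{K}}$ is not universally $\CH_0$-trivial.
\end{theorem}

The proof uses curves over the following ring. Let $A$ be the henselization of the local ring of a smooth $\O$-scheme at a generic point of its special fiber. This is an excellent discrete valuation ring with uniformizer $\varpi$. Let $F$ be its field of fractions. Choose $u_1,\ldots,u_m\in A$ whose differentials form a basis of $\Omega^1_{A/\O}$, and put $du=du_1\wedge\ldots\wedge du_m$.

Let $C$ be a smooth projective integral curve over $F$ with function field $E$. Then $\theta\mapsto du\wedge\theta$ is an isomorphism $\Omega^1_{E/F}\to\Omega^{m+1}_{E/K}$. We recall some standard facts, see \cite[\S\S6.4, 8.3, 9.2]{Liu} and \cite[\S3.6, Appendix~B]{Conrad}. The curve $C$ has a regular flat projective model $\mathcal{C}$ over $A$. By blowing up closed points of $\mathcal{C}$, one can extend to it any given morphism from $C$ to a projective space, and one can separate the closures of finitely many closed points of~$C$. The scheme $\mathcal{C}$ is a local complete intersection over $A$. If it is given locally by equations $G_1=\ldots=G_s=0$ in variables $T_0,\ldots,T_s$, suitably numbered, then its canonical sheaf $\omega_{\mathcal{C}/A}\subset\Omega^1_{E/F}$ is generated by
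\begin{equation}
\label{eq:generator}
\frac{dT_0}{\det(\partial G_i/\partial T_j)_{1\le i,j\le s}}.
\end{equation}
Finally, there is a trace map $H^1(\mathcal{C},\omega_{\mathcal{C}/A})\to A$, which over $F$ is given, up to sign, by the sum of residues.

\begin{lemma}
\label{lemma:canonical}
Equip $E$ with the absolute value defined by a component $Z$ of the special fiber of $\mathcal{C}$. If $\theta\in\Omega^1_{E/F}$ and $\|du\wedge\theta\|\le|\varpi|$, then $\theta$ is a section of $\omega_{\mathcal{C}/A}$ at the generic point of~$Z$.
\end{lemma}

\begin{proof}
Let $B$ be the local ring of this point, and let $t$ be its uniformizer. The form $du\wedge\theta$ is a combination of products of logarithmic differentials with coefficients in $\varpi B\subset tB$. Every element of $E^*$ is a unit times a power of $t$, and $\dlog t$ occurs at most once in a non-zero product. Hence $du\wedge\theta$ comes from $\Omega^{m+1}_{B/\O}$. Lift it to an $(m+1)$-form $w$ on the corresponding local ring of $A[T_0,\ldots,T_s]$. Then
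$$
w\wedge dG_1\wedge\ldots\wedge dG_s=g\,du\wedge dT_0\wedge\ldots\wedge dT_s
$$
for an element $g$ of this local ring, and $\theta$ is the product of $g$ and the generator~\eqref{eq:generator}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:criterion}]
Suppose that $X_{\overline{K}}$ is universally $\CH_0$-trivial. The hypotheses are preserved by finite extensions of $K$. Enlarging $K$ and passing to a component of $\mathcal{Y}$, we may assume that $\mathcal{Y}_K$ is geometrically integral, that $X$ has a $K$-point $P_0$, and that $c\le|\varpi|^2$. Let $P_1$ be the point of $X$ over $K(\mathcal{Y})$ given by (ii). The cycle $P_1-P_0$ is rationally equivalent to zero over $\overline{K}(\mathcal{Y})$. After one more finite extension, this holds over~$K(\mathcal{Y})$.

Define $A$ and $F$ using a generic point of the special fiber of $\mathcal{Y}$ where $\eta_{\alpha_0}$ does not vanish. There is a product $\gamma$ of $m-r$ of the forms $du_i$ such that $(\eta_{\alpha_0}\wedge\gamma)/du$ is a unit of~$A$. Since $A$ is henselian, every closed point $P$ of $X_F$ is a valued point of $X$ in a unique way. Choose an index $\alpha(P)$ dominant at $P$, with $\alpha(P_1)=\alpha_0$. Put
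$$
\mathcal{I}(P)=\mathrm{Tr}_{F(P)/F}\left(\frac{P^*\eta_{\alpha(P)}\wedge\gamma}{du}\right)\in F,
$$
and extend $\mathcal{I}$ to zero-cycles by linearity. Then $\mathcal{I}(P_1)$ is a unit, and $\mathcal{I}(P_0)=0$ because $P_0$ is defined over $K$. To get a contradiction, it is enough to show that
\begin{equation}
\label{eq:reciprocity}
\mathcal{I}\big(\phi_*\mathrm{div}(f)\big)\in\varpi A
\end{equation}
for every curve $C$ as above, every $F$-morphism $\phi\colon C\to X_F$, and every $f\in F(C)^*$.

Let $S$ be the support of $\mathrm{div}(f)$. Choose $\mathcal{C}$ so that the closures of the points of $S$ are disjoint, and the polynomials $D_\alpha$ define a morphism $\psi$ from $\mathcal{C}$ to a projective space over $A$. The closure of each $P\in S$ has exactly one closed point. For every closed point $o\in\mathcal{C}$, choose an index $\alpha(o)$ such that the corresponding coordinate of $\psi(o)$ is non-zero. If $o$ is in the closure of $P\in S$, we can and do take $\alpha(o)=\alpha(\phi(P))$. Let $W_o$ be the open subset of $\mathcal{C}$ where this coordinate is non-zero, from which we remove the closures of those points of $S$ that do not specialize to $o$. These subsets cover $\mathcal{C}$, and $W_o\cap W_{o'}\cap S=\varnothing$ for $o\ne o'$.

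Define $\theta_o\in\Omega^1_{E/F}$ by
$$
du\wedge\theta_o=\phi^*\eta_{\alpha(o)}\wedge\gamma\wedge\dlog f.
$$
This form is regular on $(W_o\cap C)\setminus S$. At a point $P\in W_o\cap S$, its residue is $\mathrm{ord}_P(f)\,(P^*\phi^*\eta_{\alpha(o)}\wedge\gamma)/du$. If a component $Z$ of the special fiber meets $W_o\cap W_{o'}$, then both $\alpha(o)$ and $\alpha(o')$ are dominant at the valued point defined by $Z$. By (i), at this point we have
$$
\|du\wedge(\theta_o-\theta_{o'})\|\le c\le|\varpi|^2.
$$
Since $\mathcal{C}$ is normal, Lemma~\ref{lemma:canonical} implies that the forms $(\theta_o-\theta_{o'})/\varpi$ constitute a \v{C}ech cocycle with values in $\omega_{\mathcal{C}/A}$. Its trace lies in $A$. Computing this trace on $C$ as the sum of residues, we find that it equals $\pm\mathcal{I}(\phi_*\mathrm{div}(f))/\varpi$. This gives~\eqref{eq:reciprocity}.
\end{proof}

We will need some notation for forms on $\P^{N-1}$. The coordinates of a valued point will always be scaled so that $\max|x_i|=1$. For $y_1,\ldots,y_s\in E$, put
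$$
\langle y_1,\ldots,y_s\rangle=\sum_{i=1}^s(-1)^{i-1}y_i\,dy_1\wedge\ldots\wedge\widehat{dy_i}\wedge\ldots\wedge dy_s.
$$
This expression is alternating and $K$-multilinear, and its seminorm is at most $|y_1\cdots y_s|$. Let $v_1,\ldots,v_N$ be the standard basis of $E^N$. For a sequence of indices $L=(l_1,\ldots,l_s)$, write $v_L$ and $dx_L$ for the corresponding exterior products. Put $\langle v_L\rangle=\langle x_{l_1},\ldots,x_{l_s}\rangle$, and extend this to an $E$-linear map on $\Lambda^sE^N$. If $v=\sum c_iv_i$, then
\begin{equation}
\label{eq:contraction}
\langle v\wedge v_L\rangle=\Big(\sum c_ix_i\Big)dx_L-\Big(\sum c_i\,dx_i\Big)\wedge\langle v_L\rangle.
\end{equation}
For a sequence $I$ of distinct indices with complement $L$, define $v^I=\pm v_L$ by the condition $v_I\wedge v^I=v_1\wedge\ldots\wedge v_N$, and put
$$
\omega_I=\langle v^I\rangle.
$$
The product of $\omega_I$ and a homogeneous rational function of degree $|I|-N$ is a rational form on $\P^{N-1}$, which is regular wherever the function is regular.

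\section{Witt vectors}
\label{section:Witt}

Let $d=p^kq\ge 4$ be as in Theorem~\ref{theorem:main}, and put
$$
\sigma=q(1+p+\ldots+p^k).
$$
If $N\le d$, then $X_d^n$ has a non-zero regular $n$-form, so that it is not universally $\CH_0$-trivial by \cite[Lemma~2.2]{Totaro}. Thus, we assume that $d<N\le\sigma$. In particular, $N\ge k+3$.

Let $\zeta$ be a primitive root of unity of order $p^{k+1}$, and put $\eps=|\zeta-1|$. Then $|p|\le\eps<1$. We use Witt vectors $w=(w_0,\ldots,w_k)$ of length $k+1$, see \cite[\S II.6]{Serre}. Their ghost components
$$
\Phi_j(w)=w_0^{p^j}+pw_1^{p^{j-1}}+\ldots+p^jw_j,\qquad 0\le j\le k,
$$
are ring homomorphisms. Put $[a]=(a,0,\ldots,0)$, and define polynomials $w_j\in\Z[x_1,\ldots,x_N]$ by
$$
w=(w_0,\ldots,w_k)=[x_1^q]+\ldots+[x_N^q].
$$
Then $\Phi_j(w)=\sum_ix_i^{qp^j}$, and \eqref{eq:Fermat} means that $\Phi_k(w)=0$. Differentiating, we get
\begin{equation}
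\label{eq:ghost}
q\sum_{i=1}^Nx_i^{qp^j-1}dx_i=\sum_{l=0}^jw_l^{p^{j-l}-1}dw_l.
\end{equation}

Consider the Witt vector $\xi=[1]+[\zeta]+\ldots+[\zeta^{p-1}]$, which is familiar from $p$-adic Hodge theory (cf. \cite[\S3]{BMS}). One has $\Phi_k(\xi)=0$, and $\Phi_j(\xi)\ne 0$ for $j<k$. Define polynomials $\Psi_j\in\Z[\zeta][z_1,\ldots,z_k]$ by
$$
(\Psi_0,\ldots,\Psi_k)=\xi\cdot(z_1,\ldots,z_k,0).
$$
If $z_j$ is given weight $p^{j-1}$, then $\Psi_j$ is weighted homogeneous of degree $p^j$. Modulo $\zeta-1$, the vector $\xi$ becomes $p$. Hence
\begin{equation}
\label{eq:Psi}
\Psi_0\equiv 0,\quad \Psi_1\equiv z_1^p,\quad\ldots,\quad\Psi_k\equiv z_k^p\pmod{\zeta-1}.
\end{equation}

\begin{lemma}
\label{lemma:close}
At every valued point of $X_d^n$, and for every $0\le j\le k$, one has
$$
\sum_ix_i^{qp^j}=O(\eps),\qquad \sum_ix_i^{qp^j-1}dx_i=O(\eps).
$$
\end{lemma}

\begin{proof}
Over a field of characteristic zero, ghost components can be prescribed arbitrarily and determine a Witt vector. Choose $z=(z_1,\ldots,z_k,0)$ so that $\Phi_j(z)=\Phi_j(w)/\Phi_j(\xi)$ for $j<k$. Since $\Phi_k(w)=\Phi_k(\xi)=0$, we have $w=\xi z$, that is, $w_j=\Psi_j(z)$ for all $j$.

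Take $j$ for which $|z_j|^{1/p^{j-1}}$ is maximal. By \eqref{eq:Psi} and homogeneity, $|z_j|^p=|w_j|\le 1$. Hence all $z_j$ are integral. Now \eqref{eq:Psi} gives $w_0=O(\eps)$ and $dw_j=O(\eps)$ for all $j$. The assertion follows from the formula for $\Phi_j$ and from~\eqref{eq:ghost}.
\end{proof}

For a sequence $I$ of $k+1$ distinct indices, let $D_I$ be the corresponding maximal minor of the matrix
$$
\Big(x_i^{qp^j-1}\Big)_{0\le j\le k,\ 1\le i\le N}.
$$
It has degree $\sigma-k-1$. Let $h$ be a product of $\sigma-N$ linear forms in $x_1,x_2,x_3$ that have integer coefficients and are non-zero modulo $p$. Then
$$
\eta_I=\frac{h\,\omega_I}{D_I}
$$
is a form of degree $N-k-2\ge 1$, regular on $\{D_I\ne 0\}$. At a valued point, put $\mu=\max_I|D_I|$.

\begin{lemma}
\label{lemma:glue}
If $|D_I|=|D_J|=\mu>0$, then $\|\eta_I-\eta_J\|\le\eps/\mu^2$.
\end{lemma}

\begin{proof}
Put $\Theta_j=\sum_ix_i^{qp^j-1}v_i$. Call an element of $\Lambda^sE^N$ integral if its coordinates have absolute value at most $1$. By \eqref{eq:contraction} and Lemma~\ref{lemma:close}, one has $\langle\Theta_j\wedge u\rangle=O(\eps)$ for every integral~$u$.

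By Cramer's rule, for each $i\in I$ there is an integral combination $v_i'$ of the vectors $v_l$, $l\notin I$, such that $v_i-v_i'$ is a combination of $\Theta_0,\ldots,\Theta_k$ with coefficients $O(1/\mu)$. Replace the factors $v_i$, $i\in I$, of the product $v^J$ by $v_i'$ one at a time. Each step changes $\langle v^J\rangle$ by $O(\eps/\mu)$. The final product is a multiple of $v^I$. Multiplying by $\Theta_0\wedge\ldots\wedge\Theta_k$, we see that it equals $(D_J/D_I)v^I$. Therefore
$$
\omega_J=\frac{D_J}{D_I}\omega_I+O(\eps/\mu).
$$
It remains to multiply by $h/D_J$.
\end{proof}

\begin{corollary}
\label{corollary:decay}
Suppose that there is a constant $c<1$ such that $|h|\,\|\omega_I\|\le c\mu$ for all $I$ at every valued point of $X_d^n$ with $\mu=\eps^{1/3}$. Then $X_d^n$ is not universally $\CH_0$-trivial.
\end{corollary}

\begin{proof}
Choose $\pi\in K$ with $|\pi|=\eps^{1/3}$. Apply Theorem~\ref{theorem:criterion} to the polynomials $D_I$ with the forms $\eta_I$, together with the polynomials $\pi x_i^{\sigma-k-1}$ with the zero forms. If two minors are dominant, then $\mu\ge\eps^{1/3}$, and their forms differ by $O(\eps^{1/3})$ by Lemma~\ref{lemma:glue}. If a minor and one of the added polynomials are dominant, then $\mu=\eps^{1/3}$, and their forms differ by $O(c)$. Thus, condition~(i) holds.

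Put $I=(1,\ldots,k+1)$. Let $\mathcal{Y}$ be the affine $\O$-scheme given in the variables $x_i$ and $z_j$ by
$$
x_N=1,\qquad w_j(x)=\Psi_j(z)\ \text{ for } 0\le j\le k,\qquad hD_I\ne 0.
$$
Its generic fiber maps to $X_d^n$, because $\Phi_k(\xi)=0$. By \eqref{eq:ghost}, the Jacobian determinant of $w_0,\ldots,w_k$ with respect to $x_1,\ldots,x_{k+1}$ is $q^{k+1}D_I$. Hence $\mathcal{Y}$ is smooth, with \'etale coordinates $x_{k+2},\ldots,x_{N-1},z_1,\ldots,z_k$. Its special fiber is not empty: take general $x_1,\ldots,x_{N-1}\in\overline{\F}_p$, find $x_N$ from $\sum x_i^q=0$, rescale, and put $z_j=w_j^{1/p}$. Since
$$
\eta_I=\pm\frac{h}{D_I}\,dx_{k+2}\wedge\ldots\wedge dx_{N-1}
$$
on $\mathcal{Y}$, condition (ii) holds as well.
\end{proof}

\section{Hypersurfaces of degree at least five}
\label{section:five}

We keep the notation of Section~\ref{section:Witt}, and fix a valued point with $\mu=\eps^{1/3}$. Note that $|p|<\mu$. Choose $a_1,\ldots,a_{k+1}$ successively among $x_1^q,\ldots,x_N^q$, with distinct indices, so that the distance $b_j$ from $a_j$ to $\Z_pa_1+\ldots+\Z_pa_{j-1}$ is as large as possible. Then
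$$
1=b_1\ge b_2\ge\ldots\ge b_{k+1}.
$$
Put $b=b_{k+1}$. Each $x_i^q$ is a $\Z_p$-linear combination of $a_1,\ldots,a_k$ up to $O(b)$.

By Moore's identity (see \cite[\S1.3]{Goss}), the determinant of the matrix $(a_i^{p^j})$, where $1\le i\le k+1$ and $0\le j\le k$, is congruent modulo $p$ to
$$
\Pi=\prod_{j=1}^{k+1}\ \prod_{0\le c_1,\ldots,c_{j-1}<p}\big(c_1a_1+\ldots+c_{j-1}a_{j-1}+a_j\big).
$$
This determinant is the product of one of the minors $D_I$ and a monomial. Hence
\begin{equation}
\label{eq:Moore}
|\Pi|\le\mu.
\end{equation}
On the other hand, each factor of $\Pi$ that ends with $a_j$ has absolute value at least $b_j\ge b$.

\begin{lemma}
\label{lemma:general}
If $N-2k-1>\sigma-d$, then $X_d^n$ is not universally $\CH_0$-trivial.
\end{lemma}

\begin{proof}
The factors of $\Pi$ are indexed by the points of $\P^k(\F_p)$. Since $a_1$ is a unit, the factors that are not units correspond to points of a proper linear subspace. Their number is thus at most $1+p+\ldots+p^{k-1}=(\sigma-d)/q$. By \eqref{eq:Moore}, we get
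$$
b^{(\sigma-d)/q}\le\mu.
$$

Let $l_1,\ldots,l_s$ be the indices not in $I$, so that $s=N-k-1$. We may assume that all $x_{l_i}$ are non-zero, since otherwise $\omega_I=0$. Then $\omega_I=x_{l_1}\cdots x_{l_s}\rho$, where $\rho$ is a signed sum of products of the forms $\dlog x_{l_i}$, and
$$
\langle x_{l_1}^q,\ldots,x_{l_s}^q\rangle=\pm q^{s-1}(x_{l_1}\cdots x_{l_s})^q\rho.
$$
Since $\|\rho\|\le 1$, the seminorm of this form is at least $\|\omega_I\|^q$. Write each $x_{l_i}^q$ as a combination of $a_1,\ldots,a_k$ plus a remainder $O(b)$, and expand the left side by multilinearity. Every non-zero term contains at least $s-k$ remainders. Thus
$$
\|\omega_I\|\le b^{(N-2k-1)/q}\le\mu^{(N-2k-1)/(\sigma-d)}.
$$
The last exponent exceeds $1$, and Corollary~\ref{corollary:decay} applies with $h=x_1^{\sigma-N}$.
\end{proof}

\begin{corollary}
\label{corollary:not-power}
Theorem~\ref{theorem:main} holds if $d$ is not a power of $2$.
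\end{corollary}

\begin{proof}
Suppose that $p$ is odd. Then $d\ge 4k+1$, so that
$$
N-2k-1\ge d-2k\ge\frac{d+1}{2}>\frac{d-q}{p-1}=\sigma-d,
$$
and Lemma~\ref{lemma:general} applies. Suppose that $p=2$ and $q\ge 3$. Then $\sigma-d=d-q\le d-3$, and Lemma~\ref{lemma:general} applies for $N\ge d+2k-1$. If $N$ is smaller, then $N\le d+2^k\le d+d/p'$ for an odd prime $p'$ dividing $q$, and we use the first case with $p'$ in place of~$p$.
\end{proof}

When $d$ is a power of $2$, we have to choose $h$ more carefully.

\begin{lemma}
\label{lemma:power}
Theorem~\ref{theorem:main} holds if $d=2^k$ and $k\ge 3$.
\end{lemma}

\begin{proof}
Here $q=1$, $\sigma=2d-1$, and $N\ge 12$ if $d=8$. Put $t=b_2$. We have $t>|2|$. Indeed, otherwise each $x_i$ would be congruent to $0$ or $a_1$ modulo $2$, which would give $\mu\le|2|$. Write $b=ts$, where $s\le 1$.

The factors of $\Pi$ with $j\ge 3$ split into $\frac{d}{2}-1$ quadruples
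$$
u,\quad u+a_1,\quad u+a_2,\quad u+a_1+a_2.
$$
There is a unit among the first two elements and a unit among the last two. The difference of the two remaining elements has absolute value at least $t$. Hence the product of a quadruple has absolute value at least $tb$. Similarly, $|a_1a_2(a_1+a_2)|\ge t$. By \eqref{eq:Moore}, we obtain
\begin{equation}
\label{eq:ts}
t^{d-1}s^{d/2-1}\le\mu.
\end{equation}
Subtracting from $a_2,\ldots,a_k$ suitable $\Z_2$-multiples of $a_1$, we make them $O(t)$. Expanding $\omega_I$ as in the proof of Lemma~\ref{lemma:general}, we now get
$$
\|\omega_I\|\le t^{k-1}b^{N-2k-1}=t^{N-k-2}s^{N-2k-1}.
$$

Put $m=\max(0,d+k+2-N)$. We claim that $h$ can be chosen, independently of the valued point, so that $|h|\le t^m$. One of the elements $x_1$, $x_2$, $x_1+x_2$ is $O(t)$. Hence we can take
$$
h=\big(x_1x_2(x_1+x_2)\big)^mx_1^{\sigma-N-3m}
$$
provided that $3m\le\sigma-N$. This is so if $2N\ge d+3k+7$, which holds under our assumptions unless $(d,N)=(16,17)$. In the latter case $m=5$ and $\sigma-N=14$. Among the seven non-empty sums of distinct variables $x_1,x_2,x_3$, at least three are $O(t)$, and we take for $h$ the square of the product of these seven sums.

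Our assumptions also give $N-2k-1\ge\frac{d}{2}$. Using \eqref{eq:ts}, we conclude that
$$
|h|\,\|\omega_I\|\le t^ds^{d/2}\le\big(t^{d-1}s^{d/2-1}\big)^{d/(d-1)}\le\mu^{d/(d-1)},
$$
and Corollary~\ref{corollary:decay} applies.
\end{proof}

\section{Stable non-rationality of the quartic $X_4^5$}
\label{section:fivefold}

In this section we take $d=4$ and $N=\sigma=7$ in Section~\ref{section:Witt}. Then $h=1$, and
$$
D_{ijl}=\pm(x_i-x_j)(x_i-x_l)(x_j-x_l)(x_i+x_j+x_l).
$$

\begin{lemma}
\label{lemma:fivefold}
At a valued point with $\mu=\eps^{1/3}$, one has $\|\omega_I\|\le\mu^{3/2}$ for all $I$.
\end{lemma}

\begin{proof}
The sum of the seven coordinates is $O(\eps)$ by Lemma~\ref{lemma:close}, so that their residues are not all equal. If the residues of $x_1$ and $x_2$ are different, then for every $l$ we have
\begin{equation}
\label{eq:cubic}
(x_l-x_1)(x_l-x_2)(x_l+x_1+x_2)=O(\mu).
\end{equation}

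Suppose that there are two different non-zero residues, say those of $x_1$ and $x_2$. Then at most one factor in \eqref{eq:cubic} is not a unit. Hence each $x_l$ is an integer combination of $x_1$ and $x_2$ up to $O(\mu)$. Since $\omega_I$ is alternating in four coordinates, we get $\|\omega_I\|\le\mu^2$.

Otherwise, we may assume that all residues are $0$ or $1$, that $x_1=1$, and that $t=x_2$ is not a unit. The number of zero residues is odd. If $x_l$ has residue $0$, then $x_l=t+O(\mu)$ by \eqref{eq:cubic}, so that
$$
(x_l-1)dx_l=(t-1)dt+O(\mu).
$$
If $x_l$ has residue $1$, put $u=x_l-1$. Then $u(u+t)=O(\mu)$. If $|u|\le|u+t|$, this gives $u=O(\mu^{1/2})$ and $u\,du=O(\mu)$. If $|u|>|u+t|$, then $|u|=|t|$, and we get $u+t=O(\mu^{1/2})$ and $u\,du=t\,dt+O(\mu)$.

Thus, up to $O(\mu)$, the form $\sum(x_l-1)dx_l$ is the product of $dt$ and a unit. By Lemma~\ref{lemma:close}, this form is $O(\eps)$. Hence $dt=O(\mu)$. It follows that $dx_l=O(\mu^{1/2})$ for all $l$, and $\|\omega_I\|\le\mu^{3/2}$.
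\end{proof}

Together with Corollary~\ref{corollary:decay}, this yields

\begin{corollary}
\label{corollary:fivefold}
The quartic $X_4^5$ is not universally $\CH_0$-trivial.
\end{corollary}

\section{Stable non-rationality of the quartics $X_4^3$ and $X_4^4$}
\label{section:threefold}

Now let $p=2$, $d=4$ and $N\in\{5,6\}$, and write $X=X_4^{N-2}$. We will use different forms, which come from a quadric section of $X$. Put
$$
\eps=|2|^{1/4},\qquad \kappa=1+\sqrt{2},\qquad \lambda=\Big(1+\frac{1}{\sqrt{2}}\Big)^{-1/2}.
$$
Then $|\kappa|=1$ and $|\lambda|=\eps$. Let $s_j$ be the elementary symmetric polynomials in $x_1,\ldots,x_N$. Define a linear form $z$ and a quadratic form $y$ by
\begin{equation}
\label{eq:zy}
s_1=\lambda z,\qquad s_2=z^2+\sqrt{2}\,y.
\end{equation}
Newton's identity $\sum x_i^4=s_1^4-4s_1^2s_2+2s_2^2+4s_1s_3-4s_4$ turns the equation of $X$ into
\begin{equation}
\label{eq:y}
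y^2+s_1^2y=s_4-s_1s_3.
\end{equation}
At a valued point, Newton's identity gives $|s_1|^4\le|2|$, so that $|z|\le 1$. Then $|y|\le 1$ by~\eqref{eq:y}. Furthermore, \eqref{eq:zy} gives
\begin{equation}
\label{eq:dy}
\sum(x_i+\kappa s_1)\,dx_i=-\sqrt{2}\,dy,\qquad \sum(x_i+\kappa s_1)\,x_i=-2\sqrt{2}\,y.
\end{equation}

Put $h=z$ if $N=5$, and $h=1$ if $N=6$. For $i\ne j$, put
$$
M_{ij}=x_i^3(x_j+\kappa s_1)-x_j^3(x_i+\kappa s_1),\qquad \eta_{ij}=\frac{h\,\omega_{ij}}{\lambda M_{ij}}.
$$
We are going to apply Theorem~\ref{theorem:criterion} to the polynomials $M_{ij}$ with the forms $\eta_{ij}$, together with all the polynomials $\sqrt[3]{2}\,(x_i-x_j)x_l^3$ with the zero forms. The latter polynomials have no common zeros on $X$. At a valued point, put
$$
\mu=\max|M_{ij}|,\qquad \mu_0=\eps^{4/3}\max|x_i-x_j|.
$$
Only the valued points with $\mu\ge\mu_0$ are relevant for condition (i). Fix such a point. By symmetry, we may assume that $x_1=1$. Put
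$$
r=\max\|dx_i\|,\qquad g=\max\big(\|dy\|,\eps^4\big).
$$
Both numbers are at most $1$.

\begin{lemma}
\label{lemma:basic}
Let $i,j,l$ be distinct indices. Whenever the denominators are non-zero, one has
$$
\|\eta_{ij}\|\le\frac{|h|\,r^{N-3}}{\eps|M_{ij}|},\qquad
\|\eta_{ij}-\eta_{il}\|\le\frac{\eps g\,|h|\,r^{N-4}}{|M_{ij}|\,|M_{il}|}.
$$
\end{lemma}

\begin{proof}
The first inequality is clear. Let $L$ be the complement of $\{i,j,l\}$, and put $v=\sum_mM_{im}v_m$, where $M_{ii}=0$. Then $v\wedge v_L=\pm(M_{il}v^{ij}-M_{ij}v^{il})$. Since $\sum x_m^4=0$ and $\sum x_m^3dx_m=0$, equalities \eqref{eq:contraction} and \eqref{eq:dy} give
$$
M_{il}\omega_{ij}-M_{ij}\omega_{il}=\pm\sqrt{2}\,x_i^3\big(2y\,dx_L-dy\wedge\langle v_L\rangle\big)=O(\eps^2gr^{N-4}).
$$
This implies the second inequality.
\end{proof}

Suppose that $\mu<1$. Since $M_{ij}\equiv x_ix_j(x_i+x_j)^2$ modulo $\lambda$, the residue of each $x_i$ is $0$ or $1$. Since $|s_1|<1$, the number of units among the coordinates is $2$, $4$ or $6$. We call this number the \emph{type} of the point, and we put the units first. We will use two expressions for $M_{1i}$, where $t_i=x_i-1$:
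\begin{align}
M_{1i}&=x_i+\kappa s_1-x_i^3(1+\kappa s_1),\label{eq:M-zero}\\
M_{1i}&=-t_i\big(2+3t_i+t_i^2+\kappa s_1(3+3t_i+t_i^2)\big).\label{eq:M-one}
\end{align}
The first one shows that $|x_i|\le\max(\mu,|s_1|)$ if $x_i$ is not a unit. The second one shows that $|M_{1i}|=|t_i|^2$ if $\eps<|t_i|<1$. Note also that $u^2=1+O(\delta)$ implies $u=1+O(\delta^{1/2})$ if $|2|\le\delta\le 1$. For types $2$ and $4$ one has $\mu_0=\eps^{4/3}$.

\begin{lemma}
\label{lemma:type-2}
At a point of type $2$, one has $r\le\mu$ and $g\le\mu^{1/2}$.
\end{lemma}

\begin{proof}
Put $\nu=\max(\mu,\eps)$. Then $x_i=O(\nu)$ for $i\ge 3$, and $1+x_2=O(\nu)$ because $s_1=O(\eps)$. Hence $s_2=1+O(\nu)$, $s_3=O(\nu)$ and $s_4=O(\nu^2)$. Now \eqref{eq:y} gives $y=O(\nu)$, so that $g\le\nu\le\mu^{1/2}$. By \eqref{eq:zy}, we have $z^2=1+O(\nu)$. Therefore
$$
\|ds_1\|\le\eps|z-1|\le\eps\nu^{1/2}\le\mu,
$$
because $\mu\ge\eps^{4/3}$. Since $\nu^3\le\mu$, it follows from \eqref{eq:M-zero} that $dx_i=O(\mu)$ for $i\ge 3$. The same is then true for $x_2=s_1-1-x_3-\ldots-x_N$.
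\end{proof}

\begin{lemma}
\label{lemma:type-4}
At a point of type $4$, put $\tau=\mu^{1/2}$. Then $|t_i|\le\tau$ for $i\le 4$, and $|x_i|\le\tau^2$ for $i\ge 5$. Moreover, the numbers $|z|$, $r$ and $g$ are at most $\tau$.
\end{lemma}

\begin{proof}
Since $\tau\ge\eps^{2/3}>\eps$, the first assertion follows from \eqref{eq:M-one}. Put $\nu=\max(\tau^2,\eps|z|)$. Then $s_1=O(\nu)$, and $x_i=O(\nu)$ for $i\ge 5$. Hence $t_1+\ldots+t_4=O(\nu)$. Expanding $s_2$ and $s_4$, we get
$$
s_2=6+O(\nu)=O(\nu),\qquad s_4=1+O(\nu).
$$
As $|\sqrt{2}|=\eps^2\le\nu$, it follows from \eqref{eq:zy} that $|z|^2\le\nu$. This gives $|z|\le\max(\tau,\eps)=\tau$, and thus $\nu=\tau^2$ and $r\le\tau$. Finally, \eqref{eq:y} gives $y^2=1+O(\tau^2)$, so that $g\le\tau$.
\end{proof}

\begin{lemma}
\label{lemma:type-6}
At a point of type $6$, put $a=\max|t_i|$, so that $\mu_0=\eps^{4/3}a$. Then $a\ge\eps$, $g\le a^{3/2}$ and $r\le\mu/a$.
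\end{lemma}

\begin{proof}
Let $e_j$ be the elementary symmetric polynomials in $t_1,\ldots,t_6$. Then $e_1=s_1-6=O(\eps)$, and
\begin{gather*}
s_2=15+5e_1+e_2,\qquad s_3=20+10e_1+4e_2+e_3,\\
s_4=15+10e_1+6e_2+3e_3+e_4.
\end{gather*}
By \eqref{eq:zy}, we have $z^2=1+O(\max(\eps,a^2))$. Thus $z$ is a unit, and $a\ge|e_1|=\eps$. In particular, $|2|\le a^3$. Hence $s_1^2=\lambda^2+O(a^3)$, $s_3=O(a^3)$ and $s_4=1+O(a^3)$. Now \eqref{eq:y} gives
$$
y^2+\lambda^2y-1=O(a^3).
$$
Therefore $y$ is within $a^{3/2}$ of a root of the polynomial $T^2+\lambda^2T-1$, and $g\le a^{3/2}$.

If $a>\eps$, then $\mu\ge a^2$ by \eqref{eq:M-one}, so that $r\le a\le\mu/a$. Suppose that $a=\eps$. Then $s_1=\lambda+O(\eps^{3/2})$, and \eqref{eq:M-one} takes the form
$$
M_{1i}=-3t_i\big(t_i+\kappa\lambda+O(\eps^{3/2})\big).
$$
The difference of the last two factors has absolute value $\eps$. Hence one of them is $O(\mu/\eps)$. Since $\mu/\eps\ge\eps^{4/3}>\eps^{3/2}$, we see that $t_i$ is within $\mu/\eps$ of one of the constants $0$ and $-\kappa\lambda$. Thus $r\le\mu/\eps$.
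\end{proof}

\begin{lemma}
\label{lemma:difference}
If $|M_{ij}|=|M_{lm}|=\mu\ge\mu_0$, then $\|\eta_{ij}-\eta_{lm}\|\le\eps^{1/3}$.
\end{lemma}

\begin{proof}
Since $x_1=1$, we have
\begin{equation}
\label{eq:pairs}
M_{ij}=x_i^3M_{1j}-x_j^3M_{1i}.
\end{equation}
Thus, if $(i,j)$ is dominant, then so is $(1,i)$ or $(1,j)$. Hence it is enough to consider two pairs with a common index. By Lemma~\ref{lemma:basic}, we have to estimate $\eps g|h|r^{N-4}/\mu^2$. If $\mu=1$, this is at most $\eps$. For types $2$ and $4$, Lemmas~\ref{lemma:type-2} and~\ref{lemma:type-4} give $g\le\mu^{1/2}$ and $|h|r^{N-4}\le\mu$, so that we get at most $\eps\mu^{-1/2}\le\eps^{1/3}$. For type $6$, Lemma~\ref{lemma:type-6} gives at most $\eps a^{-1/2}\le\eps^{1/2}$.
\end{proof}

\begin{lemma}
\label{lemma:boundary}
If $|M_{ij}|=\mu=\mu_0$, then $\|\eta_{ij}\|\le\eps^{1/9}$.
\end{lemma}

\begin{proof}
By \eqref{eq:pairs} and Lemma~\ref{lemma:difference}, we may assume that $i=1$. For type $2$, Lemmas~\ref{lemma:basic} and~\ref{lemma:type-2} give $\|\eta_{1j}\|\le\mu/\eps=\eps^{1/3}$. For type $6$, Lemmas~\ref{lemma:basic} and~\ref{lemma:type-6} give
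$$
\|\eta_{1j}\|\le\frac{\mu^2}{\eps a^3}=\frac{\eps^{5/3}}{a}\le\eps^{2/3}.
$$

Suppose that the point has type $4$, so that $\tau=\eps^{2/3}$. Unless $N=l=5$, every term of $\omega_{1l}$ contains a coordinate that is $O(\tau^2)$, or the differential of such a coordinate. Hence
\begin{equation}
\label{eq:small}
\|\eta_{1l}\|\le\frac{|h|\,r^{N-4}\tau^2}{\eps|M_{1l}|}.
\end{equation}
For $l=j$, the right side is at most $\tau^2/\eps=\eps^{1/3}$.

We are left with the case $N=j=5$. Put $a=\max_{l\le 4}|t_l|$. Then $r\le\max(a,\tau^2)$ and $|h|\le\tau$. If $a\le\eps^{8/9}$, then Lemma~\ref{lemma:basic} gives
$$
\|\eta_{15}\|\le\frac{r^2}{\eps\tau}\le\eps^{16/9-5/3}=\eps^{1/9}.
$$
If $a>\eps^{8/9}$, then $r\le a$, and $|M_{1l}|=a^2$ for some $l\le 4$. By \eqref{eq:small} and Lemma~\ref{lemma:basic},
$$
\|\eta_{1l}\|\le\frac{\tau^3}{\eps a}=\frac{\eps}{a},\qquad
\|\eta_{15}-\eta_{1l}\|\le\frac{\eps\tau^2a}{\tau^2a^2}=\frac{\eps}{a}.
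$$
Since $\eps/a<\eps^{1/9}$, we are done.
\end{proof}

Lemmas~\ref{lemma:difference} and~\ref{lemma:boundary} show that condition (i) of Theorem~\ref{theorem:criterion} holds with $c=\eps^{1/9}$.

\begin{lemma}
\label{lemma:nonzero}
Condition (ii) of Theorem~\ref{theorem:criterion} holds for the form $\eta_{N-1,N}$.
\end{lemma}

\begin{proof}
Put $M=M_{N-1,N}$, and let $D$ be the determinant with columns $(1,x_i,x_i^3)$ for $i=N-2,N-1,N$. Regard $z$ and $y$ as new variables. Let $\mathcal{Y}$ be the affine $\O$-scheme given by $x_1=1$, by the three equations \eqref{eq:zy} and \eqref{eq:y}, and by the condition $zDM\ne 0$. Its special fiber is not empty, because $s_2DM$ does not vanish identically on the hyperplane $s_1=0$ over $\overline{\F}_2$.

Modulo $\lambda$, the derivatives of the three equations with respect to $x_i$ are $1$, $x_i$ and $x_i^3+s_2x_i$. Hence their Jacobian determinant with respect to $x_{N-2},x_{N-1},x_N$ is congruent to $D$. Inverting it does not change the special fiber, and makes $\mathcal{Y}$ smooth with \'etale coordinates $x_2,\ldots,x_{N-3},z,y$. The module $\Omega^1_{\mathcal{Y}/\O}$ is then torsion free, so that in it we have
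$$
\sum dx_i=\lambda\,dz,\qquad \sum(x_i+\kappa s_1)\,dx_i=-\sqrt{2}\,dy,\qquad \sum x_i^3dx_i=0.
$$
By Cramer's rule, there is a regular function $f$ such that
$$
D\,dx_{N-2}\equiv\pm M\big(\lambda\,dz+\sqrt{2}f\,dy\big)
$$
modulo $dx_2,\ldots,dx_{N-3}$. Since $\omega_{N-1,N}=\pm dx_2\wedge\ldots\wedge dx_{N-2}$, we obtain
$$
\eta_{N-1,N}=\pm\frac{h}{D}\,dx_2\wedge\ldots\wedge dx_{N-3}\wedge\Big(dz+\frac{\sqrt{2}}{\lambda}f\,dy\Big).
$$
This form is regular on $\mathcal{Y}$ and is not zero on the special fiber. As $M$ is invertible on $\mathcal{Y}$, the quotients of all our polynomials by $M$ are regular too.
\end{proof}

\begin{corollary}
\label{corollary:threefold}
The quartics $X_4^3$ and $X_4^4$ are not universally $\CH_0$-trivial.
\end{corollary}

Theorem~\ref{theorem:main} now follows from Corollary~\ref{corollary:not-power}, Lemma~\ref{lemma:power}, and Corollaries~\ref{corollary:fivefold} and~\ref{corollary:threefold}.

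\section{Unirationality of the quartic $X_4^3$}
\label{section:unirational}

We return to the field $\mathbb{C}$, and write $X=X_4^3$. The lines that meet $X$ with multiplicity at least three at a point $x$ sweep out the cone
$$
C_x=\Big\{\xi\in\P^4\ \Big|\ \sum x_i^3\xi_i=\sum x_i^2\xi_i^2=0\Big\}.
$$
Let $\Gamma_x$ be the intersection $X\cap C_x$ with its reduced structure. Note that $x\in\Gamma_x$.

\begin{lemma}
\label{lemma:asymptotic}
There are a dense open subset $U\subset X$ and a rational map $\varphi\colon X\times\P^1\dashrightarrow X$ such that, for every $x\in U$, the set $\Gamma_x$ is an irreducible curve and $\varphi$ restricts to a dominant rational map $\{x\}\times\P^1\dashrightarrow\Gamma_x$. Moreover, each curve coincides with $\Gamma_x$ for only finitely many $x\in U$.
\end{lemma}

\begin{proof}
Let $Q$ be the quadric $\sum w_i^2=0$ in $\P^4$. Suppose that all coordinates of $x$ are non-zero, and put $a=[x_1^2:\ldots:x_5^2]\in Q$. The substitution $w_i=x_i\xi_i$ identifies $C_x$ with $Q\cap T_aQ$, which is a cone over a smooth conic. Fix a line in $Q$. For general $x$, the hyperplane $T_aQ$ meets it in a single point different from $a$, and this point singles out a ruling of $C_x$. Thus, the conic bundle formed by the rulings of the cones $C_x$ has a rational section, and is birational to $X\times\P^1$ over $X$.

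No line in $X$ passes through a general point $x$, because a free rational curve has anticanonical degree at least $2$. Hence every ruling of $C_x$ has a well defined fourth intersection point with $X$. This gives the map $\varphi$. The set $\Gamma_x$ has pure dimension one, and all its points other than $x$ arise in this way. Therefore $\Gamma_x$ is irreducible and is dominated by $\{x\}\times\P^1$.

The curve $\Gamma_x$ is not contained in a plane, since a plane through $x$ meets $C_x$ along lines. Hence $\Gamma_x$ spans the tangent hyperplane to $X$ at $x$. The last assertion follows, because this hyperplane determines $x$ up to finitely many possibilities.
\end{proof}

\begin{corollary}
\label{corollary:unirational}
The threefold $X_4^3$ is unirational.
\end{corollary}

\begin{proof}
For an irreducible subvariety $Z\subset X$ that meets $U$, let $Z^+$ be the closure of the union of the curves $\Gamma_x$ for $x\in Z\cap U$. By Lemma~\ref{lemma:asymptotic}, the variety $Z^+$ is irreducible, it contains $Z$, and it is unirational if $Z$ is. If $Z$ is a curve, then $Z^+$ is a surface.

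Pick $x\in U$, and pick $x'\in U$ outside of the surface $\Gamma_x^+$. Since $X$ is a smooth Fano variety, there is an irreducible rational curve $R$ through $x$ and $x'$, see \cite[IV.3.9, V.2.13]{KollarBook}. Then $R^+$ contains $\Gamma_x$ and $x'$. The unirational variety $(R^+)^+$ thus contains the surface $\Gamma_x^+$ and a point outside of it. Being irreducible, it coincides with $X$.
\end{proof}

This completes the proof of Theorem~\ref{theorem:quartics}.

Our estimates do not settle the three octics excluded in Theorem~\ref{theorem:main}, and they say nothing when the inequality of that theorem fails for all primes dividing $d$. For quartics, the first case that remains is the sixfold $X_4^6$.

\end{document}
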